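\documentclass[10pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ov}{\overline}
\newcommand{\dist}{\operatorname{dist}}

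\title{Convolutions of spectral measures and typical interval exchanges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ be an irreducible permutation which is not a rotation. We show that for almost every length vector, the corresponding interval exchange transformation is $\kappa$-weakly mixing for all $\kappa$, the convolution powers of its maximal spectral type are pairwise singular, and it has the generic spectral property of del Junco and Lema\'nczyk. The same holds for almost every translation flow in genus at least two.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}
Let $T$ be an automorphism of a standard probability space and let $Uf=f\circ T$. Denote by $\sigma$ the maximal spectral type of $U$ on the space $L^2_0$ of functions of zero mean, and by $\sigma^{(k)}$ its image under $\theta\mapsto k\theta$. Convolutions of these measures are the spectral types of tensor products of powers of $U$, so they govern the Cartesian products of powers of $T$. Rotations and Gaussian systems satisfy $\sigma*\sigma\ll\sigma+\delta_0$. Kolmogorov expected this ``group property'' to be universal, and counterexamples were found by Katok and Stepin~\cite{KS} and by Oseledets~\cite{Os}. In the sense of Baire category, the opposite extreme is the rule.

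\begin{thm}[\cite{dJL}]\label{t:djl}
For a generic automorphism,
\begin{equation}\label{e:djl}
\sigma^{(k_1)}*\dots*\sigma^{(k_r)}\perp\sigma^{(l_1)}*\dots*\sigma^{(l_s)}
\end{equation}
whenever the sequences $(k_1,\dots,k_r)$ and $(l_1,\dots,l_s)$ of positive integers are not rearrangements of each other.
\end{thm}

When all $k_i$ and $l_j$ equal $1$, this says that the convolution powers of $\sigma$ are pairwise singular. Stepin~\cite{St} and Katok~\cite{Ka} derived that case from \emph{$\kappa$-weak mixing} with $0<\kappa<1$, that is, from the existence of a sequence $(t_n)$ such that $U^{t_n}\to(1-\kappa)\mathrm{Id}$ weakly on $L^2_0$. Interval exchange transformations (IETs) form finite-dimensional families, in which one can ask for the same properties in the sense of Lebesgue measure.

\begin{prob}\label{p:main}
Let $\pi$ be an irreducible permutation which is not a rotation. Is almost every IET with permutation $\pi$ $\kappa$-weakly mixing? Are the convolution powers of its spectral type pairwise singular? Does it satisfy~\eqref{e:djl}?
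\end{prob}

Several other generic properties are known to be typical among such IETs. These include rigidity and simple singular spectrum~\cite{Ve2}, weak mixing~\cite{AF} and disjointness from any given ergodic system~\cite{Ch}. Local estimates for the spectral measures are given in~\cite{AFS}. For three intervals, questions like Problem~\ref{p:main} have been accessible since~\cite{KS} (see also~\cite{Ag}), because one finds two towers whose heights differ by one. Disjointness of the powers of almost every exchange of three intervals is proved in~\cite{CE}. In higher genus, the disjointness results of~\cite{BK,FKU,BU} concern special flows whose roof function has singularities or additional jumps. For a typical IET, already for the permutation $(4\,3\,2\,1)$, there is no such source of shearing, and we know of no earlier proof even of $\sigma*\sigma\perp\sigma$.

We answer all three questions in the affirmative. The main result describes weak limits along all multiples of one sequence.

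\begin{thm}\label{t:main}
Let $\pi$ be an irreducible permutation which is not a rotation. For almost every length vector, the corresponding IET has the following property. For each $\kappa\in(0,1]$ there is a sequence $(t_n)$ of positive integers such that
\begin{equation}\label{e:limit}
U^{jt_n}\longrightarrow\max(1-|j|\kappa,0)\,\mathrm{Id}\quad\text{weakly on }L^2_0,\text{ for every }j\in\Z.
\end{equation}
The same holds, with positive real $t_n$, for the vertical flow on Masur--Veech almost every translation surface in any stratum of genus at least two.
\end{thm}

\begin{thm}\label{t:conv}
The transformations and flows of Theorem~\ref{t:main} satisfy~\eqref{e:djl}. In particular, the measures $\sigma,\sigma*\sigma,\sigma*\sigma*\sigma,\dots$ are pairwise singular.\footnote{The case $r=s=1$ of~\eqref{e:djl} gives the disjointness of powers which forms the first part of Conjecture~1.10 in~\cite{CE}. For flows we treat only integer rescalings.}
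\end{thm}

Rotations and translation flows in genus one have discrete spectrum, so they must be excluded.

The proof of Theorem~\ref{t:main} has three parts.
\begin{enumerate}[(a)]
\item\label{i:a} At infinitely many scales, the system is close to one periodic orbit which repeats a word $w$ many times and then makes a detour of length $\ell$. At such a scale, \eqref{e:limit} holds approximately, provided that the periodic sequence $www\dots$ has small correlations at $\ell,2\ell,\dots$
\item\label{i:b} With $w$ fixed, $\ell$ can run through long arithmetic progressions. Their differences, together with the length of $w$, span a sublattice of corank one in the lattice of return times.
\item\label{i:c} The difference of two frequencies of $w$ is rarely resonant with this sublattice. By Wiener's argument, most choices of $\ell$ are then suitable for~\eqref{i:a}.
\end{enumerate}

The argument for~\eqref{i:c} resembles one in the paper of Ku\l{}aga-Przymus and Lema\'nczyk~\cite{KL} on skew products over rotations. To separate the $r$th power from the $s$th, they must exclude a coboundary relation for a combination of two terms, whereas the available criterion, applied at nearly periodic scales, handles one term. They write the relation a second time, after a translation by $1/r$ which fixes one term and moves the other, and divide. Our difficulty is similar: the Veech criterion and the method of Avila and Forni~\cite{AF} concern resonance with the \emph{whole} lattice of return times. The role of the translation is played here by a Dehn twist. It fixes one part of the resonance relation, and subtracting two twisted copies of the relation isolates the missing coordinate (Proposition~\ref{p:twist}).

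We also need to know that resonance with the whole lattice is rare for \emph{most} frequencies at the same scale (Proposition~\ref{p:drift}). The estimates of~\cite{AF,AFS} give, for each frequency, a set of good scales which depends on that frequency. We combine their expansion estimate for lines with a bound on spectral measures which depends only on the past of the renormalization.

Notation and the standard facts on Rauzy--Veech induction are collected in the Appendix.

\section{Results}
\subsection{Comments on the strategy}\label{s:strategy}
We first draw the consequences of Theorem~\ref{t:main}. The argument is the one used in~\cite{St,dJL}.

\begin{proof}[Proof of Theorem~\ref{t:conv}]
Let $\kappa>0$ be smaller than all $1/k_i$ and $1/l_j$, and let $(t_n)$ satisfy~\eqref{e:limit}. The left-hand side of~\eqref{e:djl} is the maximal spectral type of $U^{k_1}\otimes\dots\otimes U^{k_r}$ on $(L^2_0)^{\otimes r}$. Hence every finite measure $\rho$ which is absolutely continuous with respect to it satisfies
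$$
\widehat\rho(t_n)\to\widehat\rho(0)\prod_i(1-k_i\kappa).
$$
The same applies to the right-hand side. If~\eqref{e:djl} fails, one nonzero $\rho$ is absolutely continuous with respect to both sides. Then $\prod_i(1-k_i\kappa)=\prod_j(1-l_j\kappa)$ for all small $\kappa$, and it remains to compare the roots of these polynomials.
\end{proof}

\begin{cor}
Let $T$ be an IET as in Theorem~\ref{t:main}. If $T^{k_1}\times\dots\times T^{k_r}$ is a factor of $T^{l_1}\times\dots\times T^{l_s}$, where $k_i,l_j\geq1$, then $(k_i)$ is a rearrangement of a subsequence of $(l_j)$. In particular, the Cartesian powers of $T$ are pairwise non-isomorphic.
\end{cor}
\begin{proof}
The left-hand side of~\eqref{e:djl} is a continuous measure. It is absolutely continuous with respect to the spectral type of the second product, which is $\delta_0$ plus the sum of the convolutions given by the nonempty subsequences of $(l_j)$. Now apply Theorem~\ref{t:conv}.
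\end{proof}

We treat transformations and flows together. Fix a permutation $\pi$ on an alphabet $\cA$ with $d$ letters, and a positive vector $h\in\R^{\cA}$. The length vector $\la$ is chosen from the simplex $\Delta$ according to normalized Lebesgue measure $\PP$. Let $(T_t)$ be the special flow over the IET under the roof $h$, and let $U_tf=f\circ T_t$. We are in one of two situations.
\begin{itemize}
\item[(D)] $\pi$ is not a rotation and $h=\one=(1,\dots,1)$. We let $\cH$ be the space of $L^2$ functions of the base coordinate, so that $U_1|_{\cH}$ is the Koopman operator of the IET.
\item[(F)] $\pi$ has genus $g\geq2$, $h\in H(\pi)$, and the flow is weakly mixing for almost every $\la$. We let $\cH$ be the whole $L^2$ space.
\end{itemize}
For almost every $\la$ the IET is uniquely ergodic~\cite{Ma,Ve1}. Moreover, for $f\in\cH$ the spectral measure $\sigma_f$ on $\R$ has no atom, except for one of mass $|\int f|^2$ at $0$. In situation (D), this follows from weak mixing of the IET~\cite{AF}, since $\langle U_tf,f\rangle$ is the piecewise linear interpolation of its values at the integers.

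\begin{rem}\label{r:cases}
Either we are in situation (D) and $\one\notin H(\pi)$, or $h\in H(\pi)$ and $g\geq2$. Indeed, suppose that $g=1$ and $\one\in H(\pi)$. Then $H(\pi)\cap\Z^{\cA}=\Z\one\oplus\Z v$ for some $v$, so the translation vector of the IET equals $s\one+s'v$. Its coordinates take both signs, so $s'\neq0$. Thus $x\mapsto e^{2\pi ix/s'}$ is a nonconstant eigenfunction, which contradicts weak mixing.
\end{rem}

\subsection{Preliminary remarks}\label{s:prelim}
Write $e(t)=e^{2\pi it}$, and let $\|t\|$ be the distance from $t\in\R$ to $\Z$. In Section~\ref{s:cocycle} we fix a permutation
$$
\pi_*=\begin{pmatrix}a&\cdots&b\\ b&\cdots&a\end{pmatrix}
$$
in the Rauzy class of $\pi$, and stopping times $n_0<n_1<\dots$ at which the induction visits $\pi_*$. Put $\cC=\cA\setminus\{a,b\}$. Let $\cG_k$ be the $\sigma$-algebra generated by the Rauzy path up to time $n_k$. Let $h^k$ be the vector of heights at that time and let $q_k=\max_\alpha h^k_\alpha$. We write $h^{k+1}=A_kh^k$ and $A_{j,k}=A_{k-1}\cdots A_j$. There are constants $K\geq1$ and $c_0>0$ with the following properties.
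\begin{itemize}
\item[(R1)] $A_k\in SL(d,\Z)$ has positive entries and preserves $H(\pi_*)$, and $\min_\alpha h^k_\alpha\geq q_k/K$.
\item[(R2)] Given $\cG_k$, the normalized length vector at time $n_k$ has a density between $K^{-d}$ and $K^d$ with respect to $\PP$.
\item[(R3)] If $g\geq2$, there is $c\in\cC$ such that $|h^k_c-h^k_a-h^k_b|\geq c_0q_k$ for all $k$.
\end{itemize}
Starting from $\pi_*$, the letter $a$ can win $d-1$ times in a row, and this leads back to $\pi_*$. We denote this loop, which is a Dehn twist, by $\gamma_a$. If the induction follows $\gamma_a^N$ after time $n_k$, the heights become
\begin{equation}\label{e:twist}
h^{k,N}_a=h^k_a,\qquad h^{k,N}_\alpha=h^k_\alpha+Nh^k_a\quad(\alpha\neq a).
\end{equation}

\paragraph{Test functions}
Suppose that $f$ is constant on each horizontal floor of each tower at time $n_k$. Then $f$ is described by $d$ functions $F_\alpha$ on $[0,h^k_\alpha)$, which we call its \emph{blocks of level $k$}. The blocks of $f$ at any later time are concatenations of these, in an order determined by the Rauzy path.

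For each $k$ and each atom of $\cG_k$, fix a countable family of $d$-tuples of blocks bounded by $1$, which is $L^2$-dense among all such tuples. In situation (D) we use only blocks which are constant between consecutive integers. For $\la$ in the atom, each tuple defines a function $f\in\cH$, called a \emph{test function}. The widths of the towers tend to zero. So, for almost every $\la$, every element of $\cH$ bounded by $1$ is an $L^2$ limit of test functions.

Fix a finite family $\cF$ of test functions defined on one atom. We condition on this atom and renumber the times so that it is an atom of $\cG_0$. The blocks of level $k$ are then $\cG_k$-measurable. There are only countably many such families, so a null set may be discarded for each of them. Put
$$
\beta=\sum_{f\in\cF}\Big|\int f\Big|^4.
$$

Let $w$ be a finite word over $\cA$, read at level $k$. Concatenate the corresponding blocks of $f$ and extend the result periodically. This gives a function $F_w$ on $\R$, whose period we denote by $|w|$. Its correlation function is
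$$
c_w^f(t)=\frac1{|w|}\int_0^{|w|}F_w(u+t)\ov{F_w(u)}\,du=\int e(\theta t)\,d\nu^f_w(\theta),
$$
where $\nu_w^f$ is a measure on $|w|^{-1}\Z$ of mass at most $1$. Let $\omega_w$ be the image of $\sum_{f\in\cF}\nu_w^f\otimes\nu^f_w$ under $(\theta,\theta')\mapsto\theta-\theta'$. It is also carried by $|w|^{-1}\Z$, and
\begin{equation}\label{e:omega}
\sum_{f\in\cF}|c^f_w(t)|^2=\int e(\xi t)\,d\omega_w(\xi).
\end{equation}
Define $\omega$ in the same way from the measures $\sigma_f$. Its only possible atom is at $0$, and has mass $\beta$. Notice that a word of level $k$ is also a word of every level $j\leq k$.

Let $\cD_k$ be the partition of $\R$ into the intervals $[i/q_k,(i+1)/q_k)$, $i\in\Z$. The next lemma rests on the usual Fej\'er kernel estimate, cf.~\cite{BS}. Its point is that the bound does not depend on $w$.

\begin{lem}\label{l:dom}
There are $\cG_k$-measurable numbers $\mu_k(I)\geq0$, $I\in\cD_k$, such that $\omega_w(I)\leq\mu_k(I)$ for all words $w$ of level $k$, and $\sum_I\mu_k(I)\leq C_0$. Here $C_0$ depends only on $K$, $d$ and $\#\cF$.
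\end{lem}
\begin{proof}
Fix $f\in\cF$, put $q=q_k$, and let $SG(u,\theta)=\int_u^{u+q/2}G(t)e(-\theta t)\,dt$. By Parseval's identity,
\begin{align*}
\frac1{|w|}\int_0^{|w|}|SF_w(u,\theta)|^2du&=\int\Big|\int_0^{q/2}e((\theta'-\theta)t)\,dt\Big|^2d\nu_w^f(\theta')\\
&\geq\frac{q^2}{\pi^2}\,\nu^f_w\big([\theta-1/q,\theta+1/q]\big).
\end{align*}
By (R1), a window of length $q/2$ meets at most $K+2$ blocks, and $w$ has at most $K|w|/q$ letters. Extend the blocks $F_\alpha$ by zero. By the Cauchy--Schwarz inequality, the left-hand side above is at most
$$
\Phi(\theta)=\frac{K(K+2)}{q}\sum_{\alpha\in\cA}\int_\R|SF_\alpha(u,\theta)|^2du.
$$
Plancherel's theorem gives $\int\Phi\leq K(K+2)dq/2$. Averaging over $\theta\in I_i=[i/q,(i+1)/q)$, we obtain
$$
\nu^f_w(I_i)\leq\mu^f_i:=\frac{\pi^2}{q}\int_{I_i}\Phi,\qquad\sum_i\mu_i^f\leq\frac{\pi^2}{2}K(K+2)d.
$$
It suffices to put $\mu_k(I_l)=\sum_{f\in\cF}\sum_{i-j\in\{l,l+1\}}\mu^f_i\mu^f_j$.
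\end{proof}

\begin{lem}\label{l:limit}
For almost every $\la$ and every closed set $\Sigma\subset\R$,
$$
\limsup_{k\to\infty}\ \sup_w\omega_w(\Sigma)\leq\omega(\Sigma),
$$
where the supremum is taken over the words of level $k$.
\end{lem}
\begin{proof}
Fix $t\geq0$ and $f\in\cF$. The integral of $U_tf\cdot\ov f$ over the vertical fibre above a point of the base at time $n_0$ depends on finitely many letters of the itinerary of that point. So it is a step function. By unique ergodicity, the means of $U_tf\cdot\ov f$ over long orbit segments converge uniformly to $\langle U_tf,f\rangle$. Every block of level $k$ is read along an orbit segment of length at least $q_k/K$, and $c^f_w(t)$ is a convex combination of the corresponding means, up to $O(Kt/q_k)$. Hence $c^f_w(t)\to\langle U_tf,f\rangle$ uniformly in $w$. By~\eqref{e:omega} and L\'evy's continuity theorem, $\omega_w\to\omega$ weakly along any choice of words, and the claim follows.
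\end{proof}

We can now state~\eqref{i:c} precisely. Let $w_N=a^{N+1}b$, read at level $k$. Up to a cyclic shift, this is the word $ab$ read after $\gamma_a^N$. For $Q\in\N$ and $\vep>0$, let
$$
E_{k,N}(Q,\vep)=\big\{\xi\in\R:\ \|Q\xi(h^{k,N}_a+h^{k,N}_b)\|<\vep\text{ and }\|Q\xi h^{k,N}_c\|<\vep\text{ for all }c\in\cC\big\}.
$$
We say that $\cF$ is \emph{non-resonant} if the following holds for almost every $\la$. For all $Q\in\N$ and $\eta>0$ there are $N\geq0$ and $\vep>0$ such that
\begin{equation}\label{e:NR}
\omega_{w_N}\big(E_{k,N}(Q,\vep)\big)\leq\beta+\eta\quad\text{for infinitely many }k.
\end{equation}

\subsection{A periodic orbit with a detour}\label{s:detour}
This section contains~\eqref{i:a} and~\eqref{i:b}. Write $|m|_1$ for the sum of the coordinates of $m\in\N^{\cC}$. We call $m$ \emph{admissible} if $m=Mm'$, where $m'\in\N^{\cC}$ and $M$ is a multiple of $(|m'|_1)!$.

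\begin{lem}\label{l:cycle}
Let $m$ be admissible and $L\geq1$. Let $S$ be the IET with permutation $\pi_*$ and lengths $\la_a=L$, $\la_b=L+1$, $\la_c=m_c$ $(c\in\cC)$. Then $S$ permutes the unit cells $[i,i+1)$ of its domain cyclically. The itinerary of this cycle is $v=(ab)^Lub$, where $u$ is a word over $\cC$ which contains each $c$ exactly $m_c$ times.
\end{lem}
\begin{proof}
We label the cells by their left endpoints. The letter $a$ acts by $x\mapsto x+L+1+|m|_1$, and $b$ acts by $x\mapsto x-L-|m|_1$. So the orbit of $0$ reads $(ab)^L$ and arrives at $L$, which is the first cell carrying a letter of $\cC$.

Write the cells carrying letters of $\cC$ as $L+Mi+o$, with $0\leq i<|m'|_1$ and $0\leq o<M$. Let $s$ be the permutation of $\{0,\dots,|m'|_1-1\}$ given by the exchange of the letters of $\cC$ with lengths $m'$. Then
$$
S(L+Mi+o)=L+Ms(i)+o+1.
$$
Since $s^M=\mathrm{id}$, the orbit goes from $L+Mi$ to $L+M(i+1)$ in $M$ steps, reading only letters of $\cC$. It therefore reaches $L+|m|_1$ after exactly $|m|_1$ steps. It cannot visit a cell twice on the way, as it would then never leave these cells. So it visits each of them once. Finally, the cell $L+|m|_1$ carries the letter $b$ and is sent to $0$.
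\end{proof}

For $N\geq0$ and an admissible $m$, put
$$
H_k=h^{k,N}_a+h^{k,N}_b=|w_N|,\qquad \ell_k=h^{k,N}_b+\sum_{c\in\cC}m_ch^{k,N}_c.
$$
Let $C_k(N,m,L,\rho)$ be the following event. After time $n_k$ the induction follows $\gamma_a^N$, and the resulting length vector, rescaled to have sum $2L+1+|m|_1$, is within $\rho$ of the vector of Lemma~\ref{l:cycle} in the norm $|\cdot|_1$.

\begin{lem}\label{l:corr}
Let $J\geq1$, and let $0\leq P\leq JL$ be an integer. Write $P/L=i+y$ with $i\in\Z$ and $0\leq y<1$. On $C_k(N,m,L,\rho)$ we have, for $f\in\cF$,
$$
\big|\langle U_{PH_k}f,f\rangle-(1-y)\,c^f_{w_N}(-i\ell_k)-y\,c^f_{w_N}(-(i+1)\ell_k)\big|\leq\frac CL+C'\rho.
$$
The constant $C$ depends only on $J,N,m,K$, and $C'$ depends in addition on $L$.
\end{lem}
\begin{proof}
We drop the index $k$ and read words after $\gamma_a^N$. The ratio of any two heights is at most $(N+1)K$. Hence $\ell/H$ is bounded in terms of $N,m,K$, and an orbit segment of length $PH$ meets at most $R=R(J,L,N,K)$ towers.

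The endpoints and the translations of the rescaled induced IET differ from those of $S$ by at most $\rho$. So a point at distance more than $R\rho$ from $\Z$ has the same first $R$ letters under both maps. The part of the space lying above the other points has measure $O(\rho)$, and the total area is $|v|(1+O(\rho))$. By Lemma~\ref{l:cycle},
$$
\langle U_{PH}f,f\rangle=c^f_v(PH)+O(\rho),
$$
with a constant of the type $C'$.

Put $W=F_{ab}$, which has period $H$. We have $|v|=LH+\ell$, and $F_v(u)=W(u-n\ell)$ for $n|v|\leq u<n|v|+LH$, $n\in\Z$. Therefore
$$
F_v(u+PH)=\begin{cases}W(u-i\ell)&\text{if }i\ell\leq u<(1-y)LH,\\ W(u-(i+1)\ell)&\text{if }(1-y)LH+(i+1)\ell\leq u<LH.\end{cases}
$$
These two ranges cover $[0,|v|)$ up to a set of measure $O(J\ell)$, and $F_v=W$ on both of them. The integral of $W(u+t)\ov{W(u)}$ over an interval equals $c^f_{w_N}(t)$ times the length of the interval, up to $O(H)$. Dividing by $|v|$ gives the claim.
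\end{proof}

\begin{lem}\label{l:wiener}
Let $\cF$ be non-resonant, $J\geq1$ and $\eta>0$. For almost every $\la$ with $\beta\leq\eta$, there are $N\geq0$ and an admissible $m$ such that for infinitely many $k$,
\begin{equation}\label{e:G}
\sum_{j=1}^J\sum_{f\in\cF}|c^f_{w_N}(j\ell_k)|^2\leq4J\eta.
\end{equation}
\end{lem}
\begin{proof}
Let $d'=\#\cC$, and take an integer $R\geq d'$ with $\#\cF\cdot d'/R\leq\eta$. Consider the vectors $m^i=(1,i,\dots,i^{d'-1})\in\N^{\cC}$ for $1\leq i\leq R$. Any $d'$ of them with distinct indices have nonzero determinant. Let $V$ be the product of the absolute values of these determinants. Put $o=(\sum_i|m^i|_1)!$ and $Q=J!\,oV$, and take $N,\vep$ as in~\eqref{e:NR}.

By Cramer's rule there is $\delta>0$ with the following property. If $z\in\R^{\cC}$, $1\leq j\leq J$ and $\|jo\,m^i\cdot z\|<\delta$ for $d'$ values of $i$, then $\|Qz_c\|<\vep$ for all $c\in\cC$. Choose $M_0$ with $\#\cF/(2M_0\delta)\leq\eta$.

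Let $k$ be as in~\eqref{e:NR}, and let $\xi\in H_k^{-1}\Z$ lie outside $E_{k,N}(Q,\vep)$. The first condition defining this set holds for $\xi$, so the second one fails. Put $z=(\xi h^{k,N}_c)_{c\in\cC}$. For each $j\leq J$, fewer than $d'$ values of $i$ satisfy $\|jo\,m^i\cdot z\|<\delta$. Summing geometric series, we get
$$
\Big|\frac1{RM_0}\sum_{i\leq R}\sum_{M\leq M_0}e(jMo\,m^i\cdot z)\Big|\leq\frac{d'}R+\frac1{2M_0\delta}.
$$
The measure $\omega_{w_N}$ is carried by $H_k^{-1}\Z$, has mass at most $\#\cF$, and does not depend on $m$. By~\eqref{e:omega}, the average of $\sum_f|c^f_{w_N}(j\ell_k)|^2$ over the admissible vectors $m=Mo\,m^i$ is thus at most $\beta+3\eta\leq4\eta$. Sum over $j$. One of these finitely many vectors satisfies~\eqref{e:G} for infinitely many $k$.
\end{proof}

\begin{prop}\label{p:crit}
Assume that every finite family of test functions is non-resonant. Then the following holds for almost every $\la$. For each $\kappa\in(0,1]$ there are positive numbers $t_n\in\sum_\alpha\Z h_\alpha$ such that $U_{jt_n}\to\max(1-|j|\kappa,0)\,\mathrm{Id}$ weakly on the functions of zero mean in $\cH$, for all $j\in\Z$.
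\end{prop}
\begin{proof}
For fixed $\cF,J,\eta,N,m$, the event~\eqref{e:G} belongs to $\cG_k$. The event $C_k(N,m,L,\rho)$ says that the normalized length vector at time $n_k$ lies in a certain set of positive measure, which does not depend on $k$. By (R2) and Lemma~\ref{l:BC}, almost surely, if~\eqref{e:G} holds for infinitely many $k$, then it holds together with $C_k(N,m,L,\rho)$ for infinitely many $k$. Fix $\la$ for which this, and Lemma~\ref{l:wiener}, are true for all choices of the parameters with $\eta$ and $\rho$ rational.

Let $f_1,\dots,f_p\in\cH$ have zero mean and be bounded by $1$, and let $J\geq1$, $\delta>0$. Take a rational $\eta>0$ with $2\sqrt{J\eta}<\delta$. Approximate the $f_i$ within $\delta$ by a family $\cF$ of test functions, so closely that $\beta\leq\eta$. Take $N,m$ from Lemma~\ref{l:wiener}. Next choose $L$ and $1\leq P\leq L$ with $C/L<\delta$ and $J|P/L-\kappa|<\delta$, and then $\rho$ with $C'\rho<\delta$. Finally, take $k$ for which both~\eqref{e:G} and $C_k(N,m,L,\rho)$ hold, and put $t=PH_k$.

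By~\eqref{e:G}, $|c^f_{w_N}(-i\ell_k)|<\delta$ for $1\leq i\leq J$. Apply Lemma~\ref{l:corr} to $jP$, for $0\leq j\leq J$. This gives
$$
\langle U_{jt}f,f\rangle=\max(1-jP/L,0)\,c^f_{w_N}(0)+O(\delta),\qquad f\in\cF.
$$
The case $j=0$ shows that $c^f_{w_N}(0)=\|f\|_2^2+O(\delta)$. Hence
$$
\langle U_{jt}f_i,f_i\rangle=\max(1-j\kappa,0)\|f_i\|_2^2+O(\delta),\qquad i\leq p,\ 0\leq j\leq J,
$$
with an absolute constant. A diagonal argument and polarization give the claim for $j\geq0$. For $j<0$, pass to adjoints.
\end{proof}

\subsection{Case $\one\notin H(\pi)$}
In this case a bounded combination of the heights is constant, as observed by Veech, and non-resonance is immediate.

\begin{prop}\label{p:veech}
In situation {\rm(D)} with $\one\notin H(\pi)$, every finite family of test functions is non-resonant.
\end{prop}
\begin{proof}
By~\eqref{e:Ups} there are integer vectors $y^k\in\ker\Omega_{\pi_*}$, taking finitely many values, such that $y^k\cdot h^k=p$ is a nonzero integer independent of $k$. The coordinates $a$ and $b$ of $\Omega_{\pi_*}y$ add up to $y_b-y_a$. Hence $y^k_a=y^k_b$, and
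$$
p=y^k_a(h^k_a+h^k_b)+\sum_{c\in\cC}y^k_ch^k_c.
$$
It follows that $E_{k,0}(Q,\vep)\subset\Sigma_\vep:=\{\xi:\|Qp\xi\|\leq C\vep\}$, with $C$ independent of $k$. As $\vep\to0$, the closed sets $\Sigma_\vep$ decrease to a countable set, so $\omega(\Sigma_\vep)\to\beta$. Lemma~\ref{l:limit} now gives~\eqref{e:NR} with $N=0$.
\end{proof}

\subsection{Case $h\in H(\pi)$ -- higher genus}
We now assume that $h\in H(\pi)$ and $g\geq2$. Then $d\geq4$ and $h^k\in H(\pi_*)$. Vectors carry the Euclidean norm. For a line $\Lambda$, we denote by $|\Lambda|$ its distance from the origin.

We begin with resonance with the whole lattice. For $D\in\N$, let $R_k(D,\vep)$ be the union of those $I\in\cD_k$ which contain a point $\xi'$ with $\dist(D\xi'h^k,\Z^{\cA})<\vep$.

\begin{prop}\label{p:drift}
For almost every $\la$, all $D\in\N$ and all $\eta>0$, there is $\vep>0$ such that for infinitely many $k$,
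$$
\omega_w(R_k(D,\vep))\leq\beta+\eta\quad\text{for all words $w$ of level $k$}.
$$
\end{prop}
\begin{proof}
Fix $D,X\in\N$. Since $H(\pi_*)$ is a rational subspace, the lattice points outside it stay at a positive distance from it. Let $\vep<1$ be smaller than this distance. For $I\in\cD_j$, let $P_j(I)$ be the set of points of $\Z^{\cA}\cap H(\pi_*)$ within distance $1+D\sqrt d$ of the segment $\{D\xi h^j:\xi\in I\}$. Its cardinality is bounded in terms of $D$ and $d$.

\emph{The origin of a resonance.} Let $\xi\in R_k(D,\vep)$ with $|\xi|<X$. There are $\xi'$ and $p\in\Z^{\cA}$ with $|\xi'-\xi|\leq1/q_k$ and $|D\xi'h^k-p|<\vep$. By the choice of $\vep$, $p\in H(\pi_*)$. For $0\leq i\leq k$, put
$$
p_i=A_{i,k}^{-1}p,\qquad z_i=D\xi'h^i-p_i,\qquad\Lambda_i=\R h^i-p_i.
$$
Then $z_i\in\Lambda_i$, $z_{i+1}=A_iz_i$, $A_{i,k}\Lambda_i=\Lambda_k$ and $|\Lambda_k|<\vep$. Let $j$ be the smallest index such that $|z_i|<1$ for all $j\leq i\leq k$. If $I\in\cD_j$ contains $\xi$, then $p_j\in P_j(I)$.

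Suppose that $j\geq1$, so that $|z_{j-1}|\geq1$. Write $z_j=z'+z''$, with $z'$ parallel and $z''$ orthogonal to $h^j$. By (R1), $|h^j|\geq\sqrt d\,|h^{j-1}|\geq2|h^{j-1}|$. Hence $|A_{j-1}^{-1}z'|\leq1/2$, and so $|A_{j-1}^{-1}z''|\geq1/2$. Therefore
$$
|\Lambda_j|=|z''|\geq\delta_j:=\frac1{2\|A_{j-1}^{-1}\|}.
$$
Suppose that $j=0$. As $|\xi|<X$, the point $p_0$ belongs to a finite set which depends only on $D$, $X$ and $h^0$. So there are a constant $\delta_0>0$ and a finite set $\Xi\subset\R$ such that either $|\Lambda_0|\geq\delta_0$, or $p_0=D\xi_0h^0$ with $\xi_0\in\Xi$. In the latter case $z_k=D(\xi'-\xi_0)h^k$, whence $|\xi-\xi_0|\leq2/q_k$.

\emph{Summation over the origins.} Let $\tau$ and $\vartheta$ be given by Lemma~\ref{l:expand}, and put
$$
Y_k=\sum_{j=0}^k\ \sum_{I\in\cD_j}\mu_j(I)\sum_{\substack{p\in P_j(I)\\ |\R h^j-p|\geq\delta_j}}\big|A_{j,k}(\R h^j-p)\big|^{-\tau}.
$$
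Let $\Sigma_k=\{|\xi|\geq X\}\cup\{\xi:\dist(\xi,\Xi)\leq2/q_k\}$. We have shown that every $\xi\in R_k(D,\vep)\setminus\Sigma_k$ lies in some $I\in\cD_j$, $j\leq k$, for which the innermost sum is at least $\vep^{-\tau}$. Applying Lemma~\ref{l:dom} at each level $j\leq k$, we obtain
\begin{equation}\label{e:Y}
\omega_w(R_k(D,\vep))\leq\vep^\tau Y_k+\omega_w(\Sigma_k)
\end{equation}
for all words $w$ of level $k$.

The objects $\cD_j$, $\mu_j$, $P_j$, $h^j$ and $\delta_j$ are $\cG_j$-measurable. Conditioning the $j$th term of $Y_k$ on $\cG_j$ and using Lemma~\ref{l:expand}, we get
$$
\E Y_k\leq C\sum_{j=0}^k\vartheta^{k-j}\,\E\,\delta_j^{-\tau}\leq C',
$$
with $C'$ independent of $k$. By Fatou's lemma, almost surely $\liminf_kY_k<\infty$, for all $D$ and $X$.

Given such a $\la$, choose $X$ with $\omega(\{|\xi|\geq X\})<\eta/3$. Since $\omega(\Xi)\leq\beta$, Lemma~\ref{l:limit} gives $\sup_w\omega_w(\Sigma_k)\leq\beta+\eta/2$ for all large $k$. It remains to take $\vep$ so small that $\vep^\tau\liminf_kY_k<\eta/2$, and to use~\eqref{e:Y}.
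\end{proof}

We now pass from the whole lattice to the sublattice which appears in~\eqref{e:NR}. This step resembles the elimination argument of~\cite{KL}.

\begin{prop}\label{p:twist}
If $h\in H(\pi)$ and $g\geq2$, then every finite family of test functions is non-resonant.
\end{prop}
\begin{proof}
Fix $Q$ and $\eta$. Choose $N_0$ with $C_0(2Q+2)/N_0\leq\eta/2$, and put $D=Q\cdot N_0!$. We claim that there is a constant $C_1$, independent of $k$ and of $\vep<1/4$, with the following property:
\begin{equation}\label{e:claim}
\begin{array}{c}
\text{if $I\in\cD_k$ meets $E_{k,N}(Q,\vep)$ for more than $2Q+2$ values of $N\in[0,N_0)$,}\\
\text{then $I\subset R_k(D,C_1\vep)$.}
\end{array}
\end{equation}
Let $c$ be the letter from (R3), and put $\varphi=h^k_c-h^k_a-h^k_b$. Then $c_0q_k\leq|\varphi|\leq2q_k$. By~\eqref{e:twist}, this combination is fixed by the twist:
$$
h^{k,N}_c-(h^{k,N}_a+h^{k,N}_b)=\varphi\quad\text{for all }N.
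$$
So $\|Q\xi\varphi\|<2\vep$ on each of the sets $E_{k,N}(Q,\vep)$. As $\xi$ runs over $I$, the integer nearest to $Q\xi\varphi$ takes at most $2Q+2$ values. Under the hypothesis of~\eqref{e:claim}, we thus find $N\neq N'$ and points $\xi\in I\cap E_{k,N}(Q,\vep)$, $\xi'\in I\cap E_{k,N'}(Q,\vep)$ with the same nearest integer. Consequently
$$
Q|\xi-\xi'|\,q_k\leq4\vep/c_0.
$$
Put $z=Q\xi h^k$. The relations for $N$ and for $N'$ can now be written at the same point:
$$
\|z_c+Nz_a\|<\vep,\qquad\|z_c+N'z_a\|<\vep+4N_0\vep/c_0.
$$
Subtracting them gives $\|(N-N')z_a\|=O(\vep)$, and so $\|N_0!\,z_a\|=O(\vep)$. Since $\xi\in E_{k,N}(Q,\vep)$, we also have $\|z_b+(N+1)z_a\|<\vep$ and $\|z_{c'}+Nz_a\|<\vep$ for all $c'\in\cC$. Hence every coordinate of $N_0!\,z=D\xi h^k$ is within $O(\vep)$ of an integer. The implied constants depend only on $N_0$ and $c_0$, so~\eqref{e:claim} follows.

The set $R_k(D,C_1\vep)$ is a union of intervals of $\cD_k$. Apply~\eqref{e:claim} and Lemma~\ref{l:dom} to the remaining intervals. This yields
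$$
\frac1{N_0}\sum_{N=0}^{N_0-1}\omega_{w_N}\big(E_{k,N}(Q,\vep)\big)\leq\sup_w\omega_w\big(R_k(D,C_1\vep)\big)+\frac{C_0(2Q+2)}{N_0}.
$$
By Proposition~\ref{p:drift}, if $\vep$ is small enough, the right-hand side is at most $\beta+\eta$ for infinitely many $k$. So one value $N<N_0$ satisfies~\eqref{e:NR}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Remark~\ref{r:cases} and Propositions~\ref{p:veech} and~\ref{p:twist}, the hypothesis of Proposition~\ref{p:crit} holds in both situations (D) and (F). In situation (D) the numbers $t_n$ are integers, and we obtain the assertion for IETs.

In a stratum of genus at least two, the vertical flows are the special flows with $h$ in an open cone of positive vectors of $H(\pi)$, and the Masur--Veech measure corresponds to the Lebesgue class in $(\la,h)$, see~\cite{Ve1,Vi}. Almost all of these flows are weakly mixing~\cite{AF}, so almost every $h$ is as in (F). The conclusion of Theorem~\ref{t:main} is a Borel condition on $(\la,h)$, since it suffices to test it for rational $\kappa$ and on a countable dense set of functions. Fubini's theorem completes the proof.
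\end{proof}

\section{Appendix}
\subsection{Notation and standard facts}
Proofs of the facts recalled here can be found in~\cite{Ve1,Ve2,Vi}.

\paragraph{Interval exchanges}
A permutation $\pi$ is a pair of orderings of $\cA$, called the top and the bottom row. It is \emph{irreducible} if no proper nonempty subset of $\cA$ is an initial segment of both rows, and a \emph{rotation} if the rows differ by a cyclic shift. Let $\Omega_\pi$ be the antisymmetric matrix whose entry $(\alpha,\alpha')$ is $1$ if $\alpha$ precedes $\alpha'$ in the top row and follows it in the bottom row, and is $0$ if the two letters have the same order in both rows. The IET with lengths $\la$ cuts an interval into pieces $I_\alpha$ in the top order and translates $I_\alpha$ by $(\Omega_\pi\la)_\alpha$. The space
$$
H(\pi)=\Omega_\pi\R^{\cA}=(\ker\Omega_\pi)^\perp
$$
has dimension $2g$, where $g$ is the genus, and it contains positive vectors. The special flow under the roof $h$ moves points upwards in $\bigcup_\alpha I_\alpha\times[0,h_\alpha)$, which carries normalized Lebesgue measure.

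\paragraph{Rauzy--Veech induction}
One step of the induction compares the last intervals of the two rows, and induces on the interval shortened by the smaller of their lengths. The letter of the longer interval wins. The step is of top or bottom type according to the row of the winner. The flow is again a special flow over the induced IET, and the height of the winner is added to that of the loser. Almost every $\la$ determines, and is determined by, an infinite path in the Rauzy diagram. This path contains every finite path of the diagram infinitely often.

A finite path $\gamma$ from $\pi$ to $\pi'$ has a nonnegative matrix $B_\gamma\in SL(d,\Z)$, and the new heights are $B_\gamma h$. We have $B_\gamma H(\pi)=H(\pi')$. Given that the induction begins with $\gamma$, the new normalized length vector $\la'$ has density proportional to $(B_\gamma\one\cdot\la')^{-d}$.

Veech~\cite[\S5]{Ve2} attaches to each $\pi$ a finite set $\Upsilon(\pi)$ of integer vectors which spans $\ker\Omega_\pi$ and satisfies
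\begin{equation}\label{e:Ups}
B_\gamma^{\mathsf T}\,\Upsilon(\pi')=\Upsilon(\pi).
\end{equation}
If $\one\notin H(\pi)$, some $y\in\Upsilon(\pi)$ has $y\cdot\one\neq0$. Then $y'=(B_\gamma^{\mathsf T})^{-1}y\in\Upsilon(\pi')$ satisfies $y'\cdot B_\gamma\one=y\cdot\one$.

\subsection{The renormalization cocycle}\label{s:cocycle}
By a theorem of Rauzy~\cite{Ra}, every Rauzy class contains a permutation $\pi_*$ of the form used in Section~\ref{s:prelim}. Let $\gamma_1$ be a loop at $\pi_*$ with positive matrix. Its Perron eigenvector $v_1$ lies in $H(\pi_*)$, because this subspace is invariant and contains positive vectors.

Suppose that $g\geq2$. The forms $\varphi_c(z)=z_c-z_a-z_b$, $c\in\cC$, vanish simultaneously only on a plane, so one of them is nonzero on $H(\pi_*)$. Avila and Viana~\cite{AV} proved that the monoid of loops at $\pi_*$ is twisting on $H(\pi_*)$. In particular, it moves any nonzero vector off any given hyperplane. So there is a loop $\gamma_2$ with $\varphi_c(B_{\gamma_2}v_1)\neq0$. For large $n$, the path $\gamma_3=\gamma_1^n\gamma_2$ then satisfies
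$$
|\varphi_c(z)|\geq c_0\max_\alpha z_\alpha\quad\text{for all }z\in B_{\gamma_3}\R_+^{\cA},
$$
with some $c_0>0$. If $g=1$, put $\gamma_3=\gamma_1$.

Let $\gamma_0$ be a loop at $\pi_*$ which ends with $\gamma_3$ and whose occurrences in a path cannot overlap.\footnote{Let $\gamma_b$ be the loop in which $b$ wins $d-1$ times. If $\gamma_3$ ends with a step of top type, take $\gamma_0=\gamma_a^n\gamma_b\gamma_3$ with $n$ large. Otherwise exchange $a$ and $b$.} Let $n_0<n_1<\dots$ be the times at which the induction has just completed an occurrence of $\gamma_0$, and put $\cK=B_{\gamma_0}\R_+^{\cA}$. Each $A_k$ is the product of $B_{\gamma_0}$ and a nonnegative invertible matrix, and $h^k\in\cK$. Properties (R1)--(R3) follow, with $K$ equal to the largest entry of $B_{\gamma_0}$.

Up to conjugation by $B_{\gamma_0}$, the matrices $A_k$ form the cocycle induced on the simplex of those $\la$ whose path begins with $\gamma_0$. We use two theorems about this cocycle, which we state in conditional form by means of (R2).
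\begin{itemize}
\item \emph{Exponential tails}~\cite{Bu,AGY}. There are $\tau_0,C>0$ such that
\begin{equation}\label{e:tails}
\E\big(\|A_k\|^{\tau_0}+\|A_k^{-1}\|^{\tau_0}\,\big|\,\cG_k\big)\leq C.
\end{equation}
(The bound for the inverse follows from the one for $A_k$, since $\det A_k=1$.)
\item \emph{Expansion of lines}~\cite[\S3 and \S5]{AF}, which relies on the positivity of the second Lyapunov exponent~\cite{Fo}. Let $g\geq2$. Let $\mathcal L$ be the set of lines in $H(\pi_*)$ which miss the origin and are parallel to a vector of $\cK$. There are $\vep_0>0$ and numbers $p_n\to0$ such that
\begin{equation}\label{e:AF}
\PP\big(|A_{k,k+n}\Lambda|<e^{\vep_0n}|\Lambda|\ \big|\ \cG_k\big)\leq p_n\quad\text{for all }\Lambda\in\mathcal L\text{ and all }k.
\end{equation}
\end{itemize}
The following consequence is a variant of an estimate in~\cite[\S3]{AF}.

\begin{lem}\label{l:expand}
Let $g\geq2$. There are $\tau\in(0,\tau_0]$, $\vartheta\in(0,1)$ and $C>0$ such that
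$$
\E\big(|A_{j,k}\Lambda|^{-\tau}\,\big|\,\cG_j\big)\leq C\vartheta^{k-j}|\Lambda|^{-\tau}\quad\text{for all }j\leq k\text{ and }\Lambda\in\mathcal L.
$$
\end{lem}
\begin{proof}
Put $Z=\log(|A_{j,j+n}\Lambda|/|\Lambda|)$ and $Y=\sum_{i=j}^{j+n-1}\log\max(\|A_i\|,\|A_i^{-1}\|)$, so that $|Z|\leq Y$. By~\eqref{e:tails}, $\E(Y^2|\cG_j)\leq Cn^2$. Together with~\eqref{e:AF} and the Cauchy--Schwarz inequality, this gives
$$
\E(Z|\cG_j)\geq\vep_0n(1-p_n)-n\sqrt{Cp_n}.
$$
Fix $n$ for which the right-hand side is at least $1$. We have $e^{-\tau Z}\leq1-\tau Z+\tau^2Y^2e^{\tau Y}$. By~\eqref{e:tails}, $\E(Y^2e^{\tau Y}|\cG_j)$ is bounded uniformly for $\tau\leq\tau_0/2$. Hence, for small $\tau$,
$$
\E(e^{-\tau Z}|\cG_j)\leq1-\tau/2,
$$
uniformly in $j$ and $\Lambda$. The matrices $A_i$ map $\mathcal L$ into itself, so this inequality can be iterated over consecutive groups of $n$ steps. The fewer than $n$ remaining steps cost a constant factor, by~\eqref{e:tails}.
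\end{proof}

\subsection{A remark on the Borel--Cantelli lemma}
The events to which we apply this lemma are not adapted to $(\cG_k)$, so we include the short proof.

\begin{lem}\label{l:BC}
Let $G_k\in\cG_k$, and let $C_k$ be events with $\PP(C_k|\cG_k)\geq c>0$ for all $k$. Almost surely, if infinitely many $G_k$ occur, then infinitely many $G_k\cap C_k$ occur.
\end{lem}
\begin{proof}
Let $B_n=\bigcup_{k\geq n}(G_k\cap C_k)$. For $k\geq n$ we have $\PP(B_n|\cG_k)\geq c$ on $G_k$. The $\sigma$-algebras $\cG_k$ generate all measurable sets modulo null sets, so $\PP(B_n|\cG_k)$ tends almost surely to the indicator of $B_n$ as $k\to\infty$. Hence almost every point which lies in infinitely many $G_k$ lies in every $B_n$.
\end{proof}

\end{document}
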